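\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Lattice points in generic domains]{Exponential sums with generic phases and lattice points in generic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove van der Corput's derivative tests in many variables for an open and dense class of phases whose Hessians may degenerate. It follows that the lattice point remainder of a generic smooth domain in $\R^n$, convex or not, is $O(\lambda^{n-3+12/(n+5)}\log^3\lambda)$ for $n\geq 7$. This extends to all dimensions a theorem that Colin de Verdi\`ere proved in 1977 for $n\leq 7$. For $n\geq 8$ the remainder is smaller than that of the ball by a power of $\lambda$, and this power tends to infinity with $n$. We also obtain Weyl laws for generic elliptic operators on tori.
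\end{abstract}

\maketitle

\section{Introduction and main results}

This note is concerned with the number of lattice points in large dilates of a smooth domain in general position. Let $\Omega\subseteq\R^n$ be a compact domain with $C^\infty$ boundary, and set
\begin{equation*}
R_\Omega(\lambda,y)=\#\big((\Z^n+y)\cap\lambda\Omega\big)-|\Omega|\lambda^n,\qquad R_\Omega(\lambda)=R_\Omega(\lambda,0).
\end{equation*}
We first recall the regular case. If $\Omega$ is convex and its boundary has positive Gaussian curvature, then a theorem of Hlawka \cite{Hlawka} gives
\begin{equation}\label{eq:Hlawka}
R_\Omega(\lambda)=O\big(\lambda^{n-2+\frac{2}{n+1}}\big).
\end{equation}
The exponent was lowered by Kr\"atzel--Nowak \cite{KN}, M\"uller \cite{Mueller}, and Guo \cite{Guo}. For $n\geq4$, Guo replaced $\frac{2}{n+1}$ with $\frac{n^2+3n+8}{n^3+n^2+5n+4}$. This is the best published bound for this class of bodies that we know of. The ball shows that no exponent below $n-2$ holds for the whole class.

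If the curvature is allowed to vanish, then \eqref{eq:Hlawka} may fail. Points of vanishing curvature cannot in general be removed by a small perturbation, so one asks what happens for generic domains. Colin de Verdi\`ere \cite{CdV} proved that \emph{for $n\leq 7$, the estimate \eqref{eq:Hlawka} holds on an open and dense set of domains in the $C^\infty$ topology}; see also \cite[Chapter 6]{AGV}. His proof uses the list of generic singularities of the Gauss map, and this is the source of the restriction on $n$. As far as we know, the case $n\geq 8$ has remained open. Our aim is to settle it, with an exponent below $n-2$.

There are results in all dimensions that hold on average over rigid motions or for almost every rotation; see Varchenko \cite{Varchenko}, Guo \cite{GuoRot}, and the references there. Remainders of size $o(\lambda^{n-2})$ are known in high dimensions for irrational ellipsoids \cite{BG99,Goetze} and for certain polynomial bodies \cite{BG01}. None of these results concerns an open set of domains. We know of no earlier open set, even of convex bodies, on which $R_\Omega(\lambda)=o(\lambda^{n-2})$.

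Our argument shares some features with that of Cuenin--Schippa \cite{CS} for the Fourier transform of generic surfaces in $\R^3$. They single out an open condition on finitely many derivatives and integrate first in the non-degenerate variable. The resulting bound is stable, so it can be applied to a whole family of perturbed phases. In $d$ variables we work with the auxiliary phase
\begin{equation}\label{eq:P}
P_g(x,v,w)=\langle D^2g(x)v,w\rangle,\qquad v,w\in\R^d\setminus 0.
\end{equation}
We require that the Hessian of $P_g$ has rank at least $2d$ at every critical point. The fold and cusp singularities of \cite{CS} pass this test. In general, the condition fails only in codimension greater than $d^2/4$, and no normal forms are needed to see this. We can therefore impose it on all directional derivatives of order at most $q$ of a function $f$ at once. We call the resulting class $\cC_q$; see Definition \ref{def:class}. It is generic if $d\geq 4q+1$.

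Our first result is an estimate for exponential sums. We write $e(t)=e^{2\pi it}$.

\begin{theorem}\label{thm:sum}
Let $q\geq1$, let $U\subseteq\R^d$ be open, $K\subseteq U$ compact, and $f\in\cC_q(U)$. Then for $\lambda\geq2$, $|T|\geq\lambda$, $y\in\R^d$, and every $a\in C^{d+1}$ supported in $K$ with $\|a\|_{C^{d+1}}\leq1$, we have
\begin{equation}\label{eq:sum}
\Big|\sum_{m\in\Z^d+y}a\big(\tfrac m\lambda\big)e\big(Tf(\tfrac m\lambda)\big)\Big|\leq C\lambda^d(\log\lambda)^2\Big[\Big(\frac{|T|}{\lambda^{q+2}}\Big)^{\frac{d}{2^{q+2}-2}}+\lambda^{-\frac{d}{3\cdot2^q}}\Big],
\end{equation}
where $C$ depends only on $f$, $K$, and $q$.
\end{theorem}

The first term in brackets is the $d$-th power of the saving in van der Corput's one-dimensional test with $q+2$ derivatives \cite{GK}. To obtain it in the usual way, one would assume that $D^2\partial_\omega f$ is invertible for all $\omega\neq0$, and likewise for higher derivatives. For $d\geq3$ no function has this property. For odd $d$ this is clear, as the determinant is odd in $\omega$; for even $d$ see \cite{ALP}. Thus degenerate Hessians have to be dealt with even if $f$ is convex.

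As the main application, we bound the lattice point remainder. Let $\cD_q$ be the class of domains whose boundary is locally the graph of a function in $\cC_q$, in suitable linear coordinates. Put
\begin{equation}\label{eq:theta}
\theta(n,q)=\min\Big\{\frac{(q+1)(n-1)}{n+2^{q+2}-3},\ \frac{n-1}{3\cdot 2^q}\Big\}.
\end{equation}

\begin{theorem}\label{thm:lattice}
Let $q\geq1$ and $n\geq 4q+2$. The class $\cD_q$ is open and dense among the smooth compact domains in $\R^n$, and it is invariant under $GL_n(\R)$. For $\Omega\in\cD_q$ and $\lambda\geq2$,
\begin{equation}\label{eq:lattice}
\sup_{y\in\R^n}|R_\Omega(\lambda,y)|\leq C\lambda^{n-1-\theta(n,q)}(\log\lambda)^3,
\end{equation}
with $C$ locally uniform in $\Omega$.
\end{theorem}

\begin{corollary}\label{cor:CdV}
Each of the following estimates holds on an open and dense set of smooth compact domains in $\R^n$:
\begin{enumerate}
\item the estimate \eqref{eq:Hlawka}, for every $n\geq2$;
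\item $R_\Omega(\lambda)=O\big(\lambda^{n-3+\frac{12}{n+5}}(\log\lambda)^3\big)$, for $n\geq7$;
\item $R_\Omega(\lambda)=O\big(\lambda^{n-\log_2n+\log_2\log_2n+C_0}\big)$, where $C_0$ is an absolute constant.
\end{enumerate}
\end{corollary}

\begin{remark}
The exponent in \eqref{eq:lattice} improves on that of \cite{CdV} for $n=6,7$. For the best choice of $q$, it is less than $n-2$ for $n\geq8$, less than $n-3$ for $n\geq30$, and less than $n-4$ for $n\geq92$. Convex bodies of positive curvature form an open set, so the same bounds hold on an open and dense set of such bodies. By linear invariance, \eqref{eq:lattice} holds for every rotation of $\Omega$. We do not claim that the exponents are optimal.
\end{remark}

The second application concerns elliptic operators on the torus $(\R/2\pi\Z)^n$. For a positive definite form $F$ of even degree $k$, let $N_F(\mu)$ be the number of eigenvalues of $F(-i\nabla)$ in $[0,\mu]$, counted with multiplicity. The degree may be arbitrarily large compared to $n$.

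\begin{theorem}\label{thm:Weyl}
Let $q\geq1$, $n\geq4q+2$, and let $k\geq q+4$ be even. There is a non-zero polynomial $\Delta$ over $\mathbb{Q}$ in the coefficients of $F$ such that every positive definite form $F$ of degree $k$ with $\Delta(F)\neq0$ satisfies
\begin{equation*}
N_F(\mu)=|\{F\leq1\}|\,\mu^{\frac nk}+O\big(\mu^{\frac{n-1-\theta(n,q)}{k}}(\log\mu)^3\big),\qquad\mu\to\infty.
\end{equation*}
\end{theorem}

We use several known ideas. The differencing is that of Weyl and van der Corput. The set $\{D^2g(x)v=0\}$, which we study through $P_g$, plays the role of the multilinear variety in Birch's method \cite{Birch}. Dimension counts for generic forms were used by Rydin Myerson \cite{RM} in that setting, and by Greenleaf--Pramanik--Tang \cite{GPT} and Gressman \cite{Gressman} for oscillatory integrals. The new ingredients are Lemma \ref{lem:codim} and Propositions \ref{prop:sublevel} and \ref{prop:second}.

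\section{Preliminaries}\label{sec:prelim}

In this section we define the classes $\cC_q$ and $\cD_q$ and show that they are generic. Throughout, $d=n-1$. A neighbourhood of a domain $\Omega$ consists of its images under diffeomorphisms that are $C^\infty$-close to the identity. We use the basic facts about semialgebraic sets \cite{BCR}: they are finite unions of manifolds, they are stable under projection, and their dimension is at most that of a projection plus the largest dimension of a fibre.

\begin{definition}\label{def:class}
A smooth real function $g$ is \emph{of class $\cC_0$ at $x\in\R^d$} if for all $v,w\in\R^d\setminus0$
\begin{equation}\label{eq:condition}
\nabla P_g(x,v,w)\neq0\quad\text{or}\quad\rank D^2P_g(x,v,w)\geq2d.
\end{equation}
Here $P_g$ is given by \eqref{eq:P}, and its derivatives are taken in all $3d$ variables. A function $f$ is \emph{of class $\cC_q$ at $x$} if $\partial_{\omega_1}\cdots\partial_{\omega_p}f$ is of class $\cC_0$ at $x$ for all $0\leq p\leq q$ and all $\omega_1,\dots,\omega_p\in\R^d\setminus0$. We write $f\in\cC_q(U)$ if this holds at every point of $U$.

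A smooth compact domain $\Omega\subseteq\R^n$ belongs to $\cD_q$ if near each boundary point there are linear coordinates $(x,x_n)\in\R^d\times\R$ in which $\partial\Omega$ is the graph $x_n=f(x)$ of a function of class $\cC_q$.
\end{definition}

The class $\cC_q$ is invariant under
\begin{equation}\label{eq:invariance}
f\mapsto c\,f\circ M+\ell,\qquad c\neq0,\quad M\in GL_d(\R),\quad\ell\text{ affine}.
\end{equation}
Indeed, $P_{g\circ M}(x,v,w)=P_g(Mx,Mv,Mw)$ and $\partial_\omega(f\circ M)=(\partial_{M\omega}f)\circ M$. By homogeneity, it is enough to test unit vectors $v,w,\omega_i$.

Let $A_j=D^jg(x)$, viewed as a symmetric $j$-linear form. The point $(x,v,w)$ is critical for $P_g$ if and only if
\begin{equation}\label{eq:critical}
A_2(v,\cdot)=0,\qquad A_2(w,\cdot)=0,\qquad A_3(v,w,\cdot)=0.
\end{equation}
The Hessian of $P_g$ is the following quadratic form in $(\xi,\dot v,\dot w)\in\R^{3d}$:
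\begin{equation}\label{eq:Hessian}
A_4(v,w,\xi,\xi)+2A_3(w,\xi,\dot v)+2A_3(v,\xi,\dot w)+2A_2(\dot v,\dot w).
\end{equation}
If $\ker A_2$ is spanned by $v$, then $A_3(v,v,\cdot)$ is a non-zero multiple of $\nabla\det D^2g(x)$. Hence $P_g$ has no critical points at all at the folds and cusps of \cite{CS}.

Let $\cB$ be the set of triples $(A_2,A_3,A_4)$ for which there are unit vectors $v,w$ such that \eqref{eq:critical} holds and \eqref{eq:Hessian} has rank less than $2d$. This set is closed and semialgebraic.

\begin{lemma}\label{lem:codim}
We have $\codim\cB\geq\frac14\big((d+1)^2+3\big)$.
\end{lemma}

\begin{proof}
Take a triple in $\cB$ and corresponding vectors $v,w$. Let $V=\ker A_2$, let $G$ be the symmetric matrix of $A_3(v,\cdot,\cdot)$, and let $E=V\cap\ker G$. Then $v\in V$ and $w\in E$. Write
\begin{equation*}
\dim E=s\geq1,\qquad\dim V=b+s,\qquad W=(GV)^\perp,
\end{equation*}
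so that $\dim GV=b$ and $\dim W=d-b$.

We first bound the rank of \eqref{eq:Hessian} from below. Restrict the form to $\dot v\in V^\perp$, and split $\dot w=\dot w_1+\dot w_2\in V^\perp\oplus V$. The term $2A_2(\dot v,\dot w_1)$ is non-degenerate on $V^\perp\times V^\perp$. After shifting $\dot v$ and $\dot w_1$ by linear functions of $\xi$, the form becomes
\begin{equation*}
2A_2(\dot v,\dot w_1)+2\langle\xi,G\dot w_2\rangle+Y(\xi),\qquad Y(\xi)=A_4(v,w,\xi,\xi)+Y_0(\xi).
\end{equation*}
The quadratic form $Y_0$ depends only on $A_2,A_3,v,w$. Now split $\xi\in GV\oplus W$. A shift of $\dot w_2$ removes all terms of $Y$ that involve the component in $GV$. The rank of \eqref{eq:Hessian} is therefore at least
\begin{equation*}
2(d-b-s)+2b+\rank Y|_W.
\end{equation*}
It follows that $\rank Y|_W\leq2s-1$. In other words,
\begin{equation}\label{eq:corank}
\dim\ker (Y|_W)\geq t:=\max\{d+1-2s-b,\,0\}.
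\end{equation}

Now fix $b$ and $s$. We choose $A_2,v,E,w,A_3,A_4$ in this order and count dimensions. Symmetric matrices of corank at least $j$ have codimension $\binom{j+1}2$. Contraction with a non-zero vector maps symmetric $(j+1)$-linear forms onto symmetric $j$-linear forms, since it is a directional derivative of homogeneous polynomials. This gives the following counts:
\begin{itemize}
\item $A_2$ lies in a set of codimension $\binom{b+s+1}{2}$;
\item the choices of $v\in V$, $E\subseteq V$, $w\in E$ depend on $(b+s-1)+bs+(s-1)$ parameters;
\item the inclusion $E\subseteq\ker G$ imposes $sd-\binom s2$ independent linear conditions on $A_3$;
\item by \eqref{eq:corank}, $A_4$ lies in a set of codimension $\binom{t+1}2$.
\end{itemize}
We add the three codimensions and subtract the number of parameters. The part of $\cB$ under consideration thus has codimension at least
\begin{equation*}
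\gamma=2+s(d-1)+\binom b2+\binom{t+1}2.
\end{equation*}
By convexity, $\binom b2+\binom{t+1}2\geq\frac14\big((b+t)^2-1\big)$. If $2s\leq d+1$, then $b+t\geq d+1-2s\geq0$, and
\begin{equation*}
\gamma\geq2+s(d-1)+\frac{(d+1-2s)^2-1}{4}=\frac{(d+1)^2+3}{4}+(s-1)^2.
\end{equation*}
If $2s\geq d+2$, then $\gamma\geq2+\frac12(d+2)(d-1)\geq\frac14\big((d+1)^2+3\big)$.
\end{proof}

Let $\cP$ be the space of polynomials of degree at most $q+4$ on $\R^d$. Let $\cB_q\subseteq\cP$ be the closed semialgebraic set of those that are not of class $\cC_q$ at $0$. A function $f$ is of class $\cC_q$ at $x$ if and only if the Taylor polynomial $j_xf\in\cP$ of $f(x+\cdot)$ lies outside $\cB_q$.

\begin{proposition}\label{prop:generic}
Let $d\geq4q+1$. Then $\codim\cB_q>d$. For every $f\in C^\infty(U)$ and almost every $Q\in\cP$, we have $f+Q\in\cC_q(U)$. The class $\cD_q$ is open and dense.
\end{proposition}

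\begin{proof}
Fix $p\leq q$ and unit vectors $\omega_1,\dots,\omega_p$. For $Q\in\cP$ put $g=\partial_{\omega_1}\cdots\partial_{\omega_p}Q$. The linear map $Q\mapsto(D^2g,D^3g,D^4g)(0)$ is onto, and the vectors $\omega_i$ depend on at most $q(d-1)$ parameters. By Lemma \ref{lem:codim},
\begin{equation*}
\codim\cB_q\geq\frac{(d+1)^2+3}{4}-q(d-1)=d+\frac{3+(d-1)(d-1-4q)}{4}>d.
\end{equation*}

The map $U\times\cP\to\cP$, $(x,Q)\mapsto j_x(f+Q)$, is a submersion. So the preimage of $\cB_q$ is a finite union of manifolds of dimension less than $\dim\cP$, and its projection to $\cP$ is a null set.

Finally, let $\Omega$ be a smooth compact domain. Cover $\partial\Omega$ by finitely many open boxes $U_\alpha\times I_\alpha$, each in its own linear coordinates, such that the boundary is a graph over a neighbourhood of $\overline{U_\alpha}$. The same boxes serve for all domains in some open neighbourhood $\mathcal N$ of $\Omega$. Let $\mathcal N_\alpha\subseteq\mathcal N$ consist of the domains whose graph function is of class $\cC_q$ on $\overline{U_\alpha}$. This set is open, because $\cB_q$ is closed. It is dense in $\mathcal N$, because we may add $\chi Q$ to the graph function, where $Q\in\cP$ is small and the cutoff $\chi$ equals $1$ near $\overline{U_\alpha}$. Hence $\bigcap_\alpha\mathcal N_\alpha\subseteq\cD_q$ is open and dense in $\mathcal N$. If $\Omega\in\cD_q$, the boxes can be chosen so that this intersection contains $\Omega$. Thus $\cD_q$ is dense and open.
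\end{proof}

\section{Proof of the exponential sum estimate}\label{sec:sum}

We need a quantitative form of \eqref{eq:condition}. For $c>0$, let $\cC_0(U,c)$ be the set of real $g\in C^\infty(U)$ such that $\|g\|_{C^{2d+5}(U)}\leq c^{-1}$ and the triple $(D^2g,D^3g,D^4g)(x)$ has distance at least $c$ from $\cB$ for all $x\in U$. We denote the closed $r$-neighbourhood of a set $K$ by $K_r$.

We shall use the following standard localization twice.

\begin{lemma}\label{lem:local}
Let $K\subseteq\R^l$ be compact, let $\Phi$ be real and smooth near $K_{2r}$, and let $a\in C^N$ be supported in $K$. Then for $L\geq1$ and $\xi\in\R^l$,
\begin{equation*}
\Big|\int e\big(L(\Phi(x)-\xi\cdot x)\big)a(x)\,dx\Big|\lesssim\|a\|_{C^N}\int_{K_r}\big(1+L^{\frac12}|\nabla\Phi(z)-\xi|\big)^{-N}dz.
\end{equation*}
The constant depends only on $l$, $N$, $r$, and a bound for $\|\Phi\|_{C^{N+2}(K_{2r})}$.
\end{lemma}

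\begin{proof}
Take $\varphi\in C_c^\infty(B(0,r))$ with integral $1$. Substitute $x=z+L^{-1/2}u$ and average against $\varphi(u)\,du$. Only $z\in K_r$ contribute. For such $z$, the phase equals a constant plus
\begin{equation*}
L^{\frac12}(\nabla\Phi(z)-\xi)\cdot u+\Psi_z(u),
\end{equation*}
where $\Psi_z$ is bounded in $C^N(B(0,r))$ by Taylor's formula. So the integral in $u$ is the Fourier transform of a function supported in $B(0,r)$ whose $C^N$ norm is $O(\|a\|_{C^N})$.
\end{proof}

In the first step, we measure how often $D^2g(x)v$ is small. Here we integrate in $2d$ non-degenerate variables of $P_g$ and freeze the others, as in \cite{Littman,CS}.

\begin{proposition}\label{prop:sublevel}
Let $K\subseteq U$ be compact, $g\in\cC_0(U,c)$, and $0<\tau\leq1$. Then
\begin{equation}\label{eq:sublevel}
\big|\{(x,v)\in K\times\R^d:\ |v|\leq1,\ |D^2g(x)v|\leq\tau\}\big|\lesssim\tau^d\big(\log\tfrac2\tau\big)^2,
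\end{equation}
with a constant depending only on $K$, $U$, and $c$.
\end{proposition}

\begin{proof}
Write $P=P_g$, and let $Z\subseteq U\times(\R^d\setminus0)^2$ be compact. We claim that
\begin{equation}\label{eq:gradient}
\int_Z\big(1+L^{\frac12}|\nabla P(z)|\big)^{-2d-1}dz\lesssim L^{-d},\qquad L\geq1.
\end{equation}
Consider the maximum of $|\nabla P|$ and the $2d$-th largest singular value of $D^2P$. It is a continuous function of $(A_2,A_3,A_4,v,w)$, and it is positive if $v,w\neq0$ and the triple is not in $\cB$. By compactness it is at least $c'>0$ on $Z$, uniformly in $g\in\cC_0(U,c)$. Since $D^3P$ is bounded near $Z$, we can cover $Z$ by $O(1)$ balls, on each of which one of the following holds:
\begin{enumerate}
\item $|\nabla P|\geq c'/2$;
\item there is a subspace $X$ of dimension $2d$ such that $|\nabla P(z)-\nabla P(z')|\geq\frac{c'}2|z-z'|$ whenever $z-z'\in X$.
\end{enumerate}
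A ball of the first kind contributes $O(L^{-d-1/2})$. In a ball of the second kind, the set $\{|\nabla P|\leq t\}$ meets each translate of $X$ in a set of diameter $O(t)$, so it has measure $O(t^{2d})$. Summing over $t=2^iL^{-1/2}$, $i\geq0$, proves \eqref{eq:gradient}.

Let $\nu(\tau)$ be the measure of the part of the set in \eqref{eq:sublevel} where $|v|\geq\frac12$. Choose $\varphi\in C_c^\infty(\R^d)$ with $\hat\varphi\geq0$ everywhere and $\hat\varphi\geq1$ on the unit ball. Choose a non-negative $\chi\in C_c^\infty(U\times(\R^d\setminus0))$ equal to $1$ on $K\times\{\frac12\leq|v|\leq1\}$. Then
\begin{align*}
\nu(\tau)&\leq\iint\chi(x,v)\,\hat\varphi\big(\tau^{-1}D^2g(x)v\big)\,dx\,dv\\
&=\tau^d\iiint e\big(-P(x,v,w)\big)\chi(x,v)\varphi(\tau w)\,dx\,dv\,dw.
\end{align*}
We decompose the last integral smoothly and dyadically in $w$. The piece $|w|\lesssim1$ is $O(1)$. After rescaling, the other pieces take the form
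\begin{equation*}
L^d\iiint e\big(-LP(x,v,w)\big)\chi(x,v)\psi(w)\varphi(\tau Lw)\,dx\,dv\,dw,
\end{equation*}
where $\psi\in C_c^\infty(\R^d\setminus0)$ is fixed and $1\leq L\lesssim\tau^{-1}$ is dyadic. The amplitudes are bounded in $C^{2d+1}$. By Lemma \ref{lem:local} and \eqref{eq:gradient}, each piece is $O(1)$. Hence $\nu(\tau)\lesssim\tau^d\log\frac2\tau$.

By homogeneity in $v$, the left-hand side of \eqref{eq:sublevel} is at most
\begin{equation*}
O(\tau^d)+\sum_{1\leq2^i\leq1/\tau}2^{-id}\nu(2^i\tau),
\end{equation*}
and the claim follows.
\end{proof}

In the second step, we deduce a second derivative test that allows $\det D^2g$ to vanish.

\begin{proposition}\label{prop:second}
Let $K\subseteq U$ be compact, $g\in\cC_0(U,c)$, and let $a$ be supported in $K$ with $\|a\|_{C^{d+1}}\leq1$. Then for $\lambda\geq2$, $L>0$, and $y\in\R^d$,
\begin{equation}\label{eq:second}
\lambda^{-d}\Big|\sum_{m\in\Z^d+y}a\big(\tfrac m\lambda\big)e\big(Lg(\tfrac m\lambda)\big)\Big|\lesssim(\log\lambda)^2\max\big\{L^{\frac12}\lambda^{-1},L^{-\frac14}\big\}^d,
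\end{equation}
with a constant depending only on $K$, $U$, and $c$.
\end{proposition}

\begin{proof}
Denote the maximum by $\tau$, and note that $\tau^3\geq\lambda^{-1}$. We may suppose that $\tau\leq1$, as \eqref{eq:second} is trivial otherwise. Then $L\geq1$. Put
\begin{equation*}
M=\lambda L^{-\frac12}\geq\tau^{-1},\qquad\rho=\tau^{-1}L^{-\frac12}\leq L^{-\frac14},
\end{equation*}
and fix $0<r\leq\frac12$ with $K_{3r}\subseteq U$. By Poisson summation and Lemma \ref{lem:local}, the left-hand side of \eqref{eq:second} is bounded by a constant times
\begin{equation*}
I=\int_{K_r}\Theta\big(L^{\frac12}\nabla g(z)\big)\,dz,\qquad\Theta(\zeta)=\sum_{l\in\Z^d}\big(1+|\zeta-Ml|\big)^{-d-1}.
\end{equation*}
The function $\Theta$ is $M\Z^d$-periodic, and its integral over a period cell is $O(1)$. Moreover, $\Theta(\zeta)\sim\Theta(\zeta')$ if $|\zeta-\zeta'|\lesssim1$.

Substitute $z=x+\rho v$ and average over $|v|\leq r$. Since $L^{1/2}\rho=\tau^{-1}$ and $L^{1/2}\rho^2\leq1$, Taylor's formula gives
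\begin{equation*}
I\lesssim\int_{K_{2r}}\int_{|v|\leq r}\Theta\big(L^{\frac12}\nabla g(x)+\tau^{-1}D^2g(x)v\big)\,dv\,dx.
\end{equation*}
For fixed $x$, the argument of $\Theta$ stays in a ball of radius $O(\tau^{-1})=O(M)$. Cover this ball by a grid of cubes of diameter $1$. These cubes meet only $O(1)$ period cells, so the suprema of $\Theta$ on them have sum $O(1)$. The set of $v$ for which the argument lies in a given cube is contained in a translate of
\begin{equation*}
\{v:\ |v|\leq1,\ |D^2g(x)v|\leq\tau\}.
\end{equation*}
So the inner integral is at most a constant times the measure of this set. We conclude by Proposition \ref{prop:sublevel}, applied to $K_{2r}$.
\end{proof}

In the last step, we difference the phase. The uniformity of Proposition \ref{prop:second} in $g$ is essential here.

\begin{proof}[Proof of Theorem \ref{thm:sum}]
By conjugation we may suppose that $T>0$. For a function $u$ on $\Z^d+y$ and $h\in\Z^d$, write
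\begin{equation*}
S(u)=\lambda^{-d}\sum_mu(m),\qquad u_h(m)=u(m+h)\overline{u(m)}.
\end{equation*}
Let $u(m)=a(m/\lambda)e(Tf(m/\lambda))$ and
\begin{equation*}
\sigma=\max\Big\{\big(T\lambda^{-q-2}\big)^{\frac1{2^{q+2}-2}},\ \lambda^{-\frac1{3\cdot2^q}}\Big\}.
\end{equation*}
We have to show that $|S(u)|\lesssim\sigma^d(\log\lambda)^2$, so we may assume that $\sigma$ is smaller than any given constant. For $0\leq p\leq q$ set
\begin{equation*}
\tau_p=\sigma^{2^p},\qquad T_p=\lambda^{p+2}\tau_p^2\,\tau_1\cdots\tau_p=\lambda^{p+2}\sigma^{2^{p+2}-2}.
\end{equation*}
By the choice of $\sigma$, we have $\lambda\tau_p^3\geq1$ and $T\leq T_q$. Also $T_p/T_{p-1}=\lambda\tau_p^2\geq1$ for $p\geq1$.

Fix an open set $U'\supseteq K$ with compact closure in $U$. By compactness there is $c>0$ such that
\begin{equation}\label{eq:compact}
\partial_{\omega_1}\cdots\partial_{\omega_p}f\in\cC_0(U',2c)\quad\text{for all }p\leq q\text{ and all unit vectors }\omega_i.
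\end{equation}

\textbf{Case 1:} $T\leq T_0$. Then $T^{1/2}\lambda^{-1}\leq\sigma$. Moreover $T^{-1/4}\leq\lambda^{-1/4}\leq\sigma$, since $q\geq1$. The claim is Proposition \ref{prop:second} with $g=f$.

\textbf{Case 2:} $T_{p-1}<T\leq T_p$ for some $1\leq p\leq q$. Choose
\begin{equation*}
H_i=\tau_i^{-1}\quad(1\leq i<p),\qquad H_p=\tau_p^{-1}T_p/T.
\end{equation*}
Then $\tau_i^{-1}\leq H_i\leq\lambda\tau_i\leq\lambda\sigma$ for all $1\leq i\leq p$.

Recall the Weyl--van der Corput inequality. For $1\leq H\leq\lambda$,
\begin{equation*}
|S(u)|^2\lesssim H^{-d}+H^{-d}\sum_{0<|h|\leq H}|S(u_h)|.
\end{equation*}
It holds for every $u$ with $|u|\leq1$ that is supported in a ball of radius $O(\lambda)$. To see this, average over the integer shifts of length at most $H/2$ and apply the Cauchy--Schwarz inequality. We apply it $p$ times and use H\"older's inequality. Since $H_i^{-2^{p-i}}\leq\tau_p$, we obtain
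\begin{equation}\label{eq:Weyl}
|S(u)|^{2^p}\lesssim\tau_p^d+(H_1\cdots H_p)^{-d}\sum_{\substack{0<|h_i|\leq H_i\\1\leq i\leq p}}|S(u_{h_1\dots h_p})|.
\end{equation}

Let $\omega_i=h_i/|h_i|$. Then $u_{h_1\dots h_p}(m)=a_h(m/\lambda)e(Lg_h(m/\lambda))$, where $a_h$ is supported in $K$ and bounded in $C^{d+1}$, and
\begin{align*}
g_h(x)&=\int_{[0,1]^p}(\partial_{\omega_1}\cdots\partial_{\omega_p}f)\Big(x+\sum_{i=1}^p\frac{t_ih_i}{\lambda}\Big)dt,\\
L&=T\prod_{i=1}^p\frac{|h_i|}{\lambda}=\lambda^2\tau_p^2\prod_{i=1}^p\frac{|h_i|}{H_i}.
\end{align*}
As $|h_i|\leq\lambda\sigma$, the function $g_h$ differs from $\partial_{\omega_1}\cdots\partial_{\omega_p}f$ by $O(\sigma)$ in $C^{2d+5}(U')$. For small $\sigma$, \eqref{eq:compact} therefore gives $g_h\in\cC_0(U',c)$. Furthermore, using $\lambda\tau_p^3\geq1$, we have
\begin{equation*}
L^{\frac12}\lambda^{-1}\leq\tau_p,\qquad L^{-\frac14}\leq\tau_p\prod_{i=1}^p\Big(\frac{H_i}{|h_i|}\Big)^{\frac14}.
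\end{equation*}
Proposition \ref{prop:second} yields
\begin{equation*}
|S(u_{h_1\dots h_p})|\lesssim\tau_p^d(\log\lambda)^2\prod_{i=1}^p\Big(\frac{H_i}{|h_i|}\Big)^{\frac d4}.
\end{equation*}
We insert this into \eqref{eq:Weyl} and use $\sum_{0<|h|\leq H}(H/|h|)^{d/4}\lesssim H^d$. The result is $|S(u)|^{2^p}\lesssim\sigma^{2^pd}(\log\lambda)^2$, which completes the proof.
\end{proof}

\begin{remark}\label{rem:stable}
The constant in \eqref{eq:sum} depends on $f$ only through \eqref{eq:compact} and bounds for finitely many derivatives near $\overline{U'}$. It is therefore uniform under small $C^\infty$ perturbations of $f$.
\end{remark}

\section{Applications}

We now apply Theorem \ref{thm:sum} to lattice points and to eigenvalues.

\subsection{Lattice points in generic domains}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
The class $\cD_q$ is open and dense by Proposition \ref{prop:generic}, and it is linearly invariant by definition. Let $\Omega\in\cD_q$ and $\theta=\theta(n,q)$.

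We first adapt the coordinates to the lattice. Fix a boundary point and coordinates as in Definition \ref{def:class}. Since $\cB_q$ is closed, the graph function stays of class $\cC_q$ near this point if we tilt the last axis slightly. So we may suppose that this axis is spanned by a primitive vector of $\Z^n$. Complete this vector to a basis of $\Z^n$. Passing to that basis changes the graph function by a transformation of the form \eqref{eq:invariance}. Hence, after a change of variables in $GL_n(\Z)$, the domain is locally given by $x_n\leq f(x)$ with $f\in\cC_q(U)$.

By a partition of unity, it suffices to compare
\begin{equation*}
\mathcal N=\sum_{m\in(\Z^n+y)\cap\lambda\Omega}\chi(m/\lambda)\qquad\text{with}\qquad\lambda^n\int_\Omega\chi,
\end{equation*}
where $\chi\in C_c^\infty$ is non-negative and supported either in the interior of $\Omega$ or in one such chart. In the first case the difference is $O(1)$ by Poisson summation. Consider the second case, and write $m=(m',m_n)$, $y=(y',y_n)$.

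Let $\delta=\lambda^{-\theta}$. Take a smooth function $0\leq\eta\leq1$ with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[0,\infty)$. Put $\eta_+(s)=\eta(s/\delta)$ and $\eta_-(s)=\eta(s/\delta-1)$. Then $\mathcal N_-\leq\mathcal N\leq\mathcal N_+$, where
\begin{equation*}
\mathcal N_\pm=\sum_{m\in\Z^n+y}\chi(m/\lambda)\,\eta_\pm\big(\lambda f(m'/\lambda)-m_n\big).
\end{equation*}
Poisson summation in $m_n$ gives
\begin{equation}\label{eq:Poisson}
\mathcal N_\pm=\sum_{j\in\Z}e(jy_n)\sum_{m'\in\Z^d+y'}a_j(m'/\lambda)\,e\big(-j\lambda f(m'/\lambda)\big),
\end{equation}
with
\begin{equation*}
a_j(x)=\int\chi\big(x,f(x)-s/\lambda\big)\eta_\pm(s)e(js)\,ds.
\end{equation*}
All $a_j$ are supported in a fixed compact subset of $U$.

For $j=0$ we have
\begin{equation*}
a_0(x)=\lambda\int_{-\infty}^{f(x)}\chi(x,t)\,dt+O(\delta).
\end{equation*}
The integral is a fixed function in $C_c^\infty(U)$. By Poisson summation in $m'$, the term $j=0$ in \eqref{eq:Poisson} equals $\lambda^n\int_\Omega\chi+O(\delta\lambda^d)$.

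Let $j\neq0$. For $l\geq1$, the $l$-th derivative in $s$ of $\chi(x,f(x)-s/\lambda)\eta_\pm(s)$ has norm $O(\delta^{1-l})$ in $L^1(ds)$. The same is true after any fixed number of derivatives in $x$. Integration by parts with $l=1$ and $l=d+1$ shows that
\begin{equation*}
\|a_j\|_{C^{d+1}}\lesssim|j|^{-1}(1+\delta|j|)^{-d}.
\end{equation*}
Put $\kappa=d/(2^{q+2}-2)<d$, and apply Theorem \ref{thm:sum} with $T=-j\lambda$. The terms $j\neq0$ in \eqref{eq:Poisson} contribute at most a constant times
\begin{align*}
&\lambda^d(\log\lambda)^2\sum_{j\geq1}\frac{1}{j(1+\delta j)^{d}}\Big[\Big(\frac{j}{\lambda^{q+1}}\Big)^\kappa+\lambda^{-\frac d{3\cdot2^q}}\Big]\\
&\qquad\lesssim\lambda^d(\log\lambda)^3\Big[\lambda^{-\kappa(q+1-\theta)}+\lambda^{-\frac d{3\cdot2^q}}\Big].
\end{align*}
The first entry of the minimum in \eqref{eq:theta} equals $(q+1)\kappa/(1+\kappa)$. Thus $\kappa(q+1-\theta)\geq\theta$, and both terms in the last bracket are at most $\lambda^{-\theta}$. This proves \eqref{eq:lattice}.

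The same charts and cutoffs serve for all nearby domains. By Remark \ref{rem:stable}, the constant is locally uniform.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CdV}]
For $n\geq7$ we have $\theta(n,1)=\frac{2(n-1)}{n+5}=2-\frac{12}{n+5}$, which gives (2). For $n\geq8$ the exponent in (2) is less than $n-2$, so (1) follows. For $n\leq7$, (1) is the theorem of Colin de Verdi\`ere \cite{CdV} stated in the introduction.

In (3) we may suppose that $n$ is large. Choose $q$ with
\begin{equation*}
2^q\leq\frac{d}{3\log_2d}<2^{q+1}.
\end{equation*}
Then $n\geq4q+2$ and $q+1\leq\log_2d$. The second entry in \eqref{eq:theta} is at least $\log_2d$. The first is at least $(q+1)(1-2^{q+2}/d)\geq q-\frac13$. Hence $\theta(n,q)\geq\log_2n-\log_2\log_2n-O(1)$.
\end{proof}

\subsection{The Weyl law on the torus}

\begin{proof}[Proof of Theorem \ref{thm:Weyl}]
Let $\mathcal F$ be the open cone of positive definite forms of degree $k$. For $F\in\mathcal F$, the set $\Omega_F=\{F\leq1\}$ is compact, and its boundary is smooth by Euler's identity. The eigenvalues of $F(-i\nabla)$ are the numbers $F(m)$, $m\in\Z^n$. Hence
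\begin{equation*}
N_F(\mu)=\#\big(\Z^n\cap\mu^{1/k}\Omega_F\big).
\end{equation*}
By Theorem \ref{thm:lattice}, it suffices to find $\Delta$ such that $\Delta(F)\neq0$ implies $\Omega_F\in\cD_q$.

For $1\leq i\leq n$, consider the manifold
\begin{equation*}
\mathcal I_i=\{(F,z)\in\mathcal F\times\R^n:\ F(z)=1,\ \partial_iF(z)\neq0\},
\end{equation*}
which has dimension $\dim\mathcal F+d$. Near $z$, the equation $F=1$ determines the $i$-th coordinate as a function $f$ of the others. Let $J_i(F,z)\in\cP$ be the Taylor polynomial of $f$ at the corresponding point.

We claim that $J_i$ is a submersion. If $F$ is varied in the direction of a form $G$, then the variation of $f$ is $-G/\partial_iF$, evaluated on the graph. Choose a linear form $\ell$ with $\ell(z)=1$. By Euler's identity, $\zeta\mapsto\zeta/\ell(\zeta)$ is a local diffeomorphism from $\partial\Omega_F$ to the hyperplane $\{\ell=1\}$ near $z$. We have $G(\zeta)=\ell(\zeta)^kG(\zeta/\ell(\zeta))$, and $G|_{\{\ell=1\}}$ is an arbitrary polynomial of degree at most $k$. Since $k\geq q+4$, the variation of $f$ can have any prescribed jet of order $q+4$. This proves the claim.

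By Proposition \ref{prop:generic}, the sets $J_i^{-1}(\cB_q)$ have dimension less than $\dim\mathcal F$. The union $\mathcal E$ of their projections to $\mathcal F$ is therefore a null set, and $\Omega_F\in\cD_q$ for $F\notin\mathcal E$. The maps $J_i$ are rational, and they and $\cB_q$ are defined over $\mathbb Q$. By the Tarski--Seidenberg theorem, $\mathcal E$ is described by sign conditions on finitely many non-zero polynomials over $\mathbb Q$. Let $\Delta$ be their product. A point of $\mathcal E$ with $\Delta\neq0$ would be an interior point of $\mathcal E$. Hence $\Delta$ vanishes on $\mathcal E$.
\end{proof}

\begin{remark}
Theorem \ref{thm:Weyl} applies to every positive definite form whose coefficients are algebraically independent. It also applies to a dense set of forms with rational coefficients. For such a form, the values $F(m)\leq\mu$ lie in a set of $O(\mu)$ numbers. So $\#(\Z^n\cap\lambda\Omega_F)$ has jumps of size $\gtrsim\lambda^{n-k}$ at arbitrarily large $\lambda$. Taking the even $k\in\{q+4,q+5\}$, we see that \eqref{eq:lattice} cannot hold on all of $\cD_q$ with a number greater than $q+4$ in place of $\theta(n,q)$. For comparison, $\theta(n,q)\to q+1$ as $n\to\infty$.
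\end{remark}

\end{document}
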